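\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{A short proof of subconvexity for standard $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Nelson's subconvex bound for standard $L$-functions on $\GL_n$ over $\Q$, valid whenever the archimedean parameters have comparable sizes, and in particular in the $t$-aspect. The relative saving in the exponent improves from order $n^{-5}$ to order $n^{-3}$.
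\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $\pi$ denotes a unitary cuspidal automorphic representation of $\GL_n$ over $\Q$, and $L(\pi,s)$ the finite part of its standard $L$-function. We write $q$ for the finite conductor of $\pi$, and define its archimedean parameters $t_1,\dots,t_n$ by $L(\pi_\infty,s)=\prod_j\Gamma_\R(s+t_j)$. Nelson \cite{N1} obtained the first power saving over the convexity bound that applies for every $n$. Our aim is to reprove his theorem by a much shorter argument.

\subsection{The $t$-aspect}
For $n\ge 2$, set
\[
\delta_n^\flat:=\frac{1}{2n^2(n-1)}.
\]

\begin{theorem}\label{thm:t}
Let $n\ge2$ and $\delta<\delta_n^\flat$. Then $L(\pi,\frac12+it)\ll_{\pi,\delta}(1+|t|)^{(1-\delta)n/4}$ for $t\in\R$.
\end{theorem}

\subsubsection*{Earlier work}
For $n=1$, subconvexity goes back to Weyl and Hardy--Littlewood; see \cite{HB} for a bound that is uniform in the conductor. For $n=2$ see \cite{Go,MV}, and for $n=3$ see \cite{Mu}. In these ranks, specialized methods give better exponents than ours. For general $n$, Nelson \cite[Theorem 1.1]{N1} proved Theorem \ref{thm:t} in the smaller range
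\[
\delta<\delta_n^\sharp:=\frac{2}{3n^5-2n^4-n^2}=\frac{4}{3n^2+n+1}\,\delta_n^\flat,
\]
building on \cite{NV,N2}. Yang \cite{Y} extended this to $\delta<1/(n(n+1)(3n-1))$ by means of a regularized relative trace formula, retaining the test functions of \cite{N1} and the volume estimates of \cite{N2}. Analogues at finite places are due to Marshall \cite{Mar} and Hu--Nelson \cite{HN1,HN2}.

\subsection{Uniform parameter growth}
The general statement is as follows.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $\delta<\delta_n^\flat$ and $C_0>c_0>0$. If $T\ge1$ and
\begin{equation}\label{eq:upg}
c_0T\le |t_j|\le C_0T\qquad(1\le j\le n),
\end{equation}
then
\[
L(\pi,\tfrac12)\ll_{n,\delta,c_0,C_0} q^{1/2}\,T^{(1-\delta)n/4}.
\]
\end{theorem}

Since $\delta_n^\flat>\delta_n^\sharp$, this contains \cite[Theorem 1.2(b)]{N1}. Part (a) of that theorem concerns families in which $\min_j|t_j|\gg 1+\max_j|t_j|$. It is classical for $n=1$, and follows for $n\ge2$ on taking $T=1+\max_j|t_j|$.

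\begin{proof}[Deduction of Theorem \ref{thm:t}]
For large $|t|$, apply Theorem \ref{thm:main} to $\pi\otimes|\det|^{it}$ with $T=|t|$. For bounded $t$, use continuity.
\end{proof}

\subsection{Discussion of the proof}

\subsubsection{Overview}
The starting point is that of \cite{N1}. Put $r=n-1$. A cusp form $\varphi\in\pi$ is integrated over $H=\GL_r$ against a wave packet $\Psi$ of Eisenstein series. This period sees the $r$th power of $L(\pi,\frac12)$, and it is estimated by amplification. We also take from \cite{N1} the choice of $\varphi$, given by a narrow bump in the Kirillov model, and the companion matrix $\tau$ that describes its frequency.

Three long arguments are needed in \cite{N1} to carry out this plan: growth bounds for $\Psi$, the microlocal analysis of $\varphi$, and the volume bound of \cite{N2}. We replace each of them. No result of \cite{N1,N2,NV} or their sequels is used. What we quote is the standard theory recalled in \S\ref{sec:prelim}, together with Capelli's identity.

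\subsubsection{The cusp}
The pretrace inequality forgets everything about $\varphi$ except its norm. The burden of controlling the cusp then falls on $\Psi$. This is the reason for Part 4 of \cite{N1}, and for much of the work in Part 2. We apply Cauchy--Schwarz with a weight instead, so that the burden falls on $\varphi$. What we need is that $|\varphi|^2$ has essentially bounded integral against a height function, and this follows from the Rankin--Selberg integral for $\pi\times\tilde\pi$. Of $\Psi$ we use only its $L^2$-norm and the actions of the center and the Hecke operators.

An estimate of this kind for spherical cusp forms appears as an illustration in \cite[Part 4, ``Simpler variants'']{N1}. So does the use of the inverse transpose, which is credited there to \cite{BHM}. Our observation is that this easy case suffices, once it is applied on the larger group.

\subsubsection{The test vector}
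In the Kirillov model, restricted to the open Bruhat cell, the whole Lie algebra of $\GL_n(\R)$ acts by differential operators. Qualitatively, this is implicit in work of Kostant \cite{Ko} and Jacquet \cite[\S3]{J}. We bound the coefficients of these operators by expanding the Capelli determinant along its last row. Nelson uses the same expansion in \cite[Part 3]{N1}, and inverts it approximately with a symbol calculus. We first compose it with the Whittaker functional, which makes the system triangular and exactly solvable. The fundamental theorem of calculus then gives an exact reproducing formula, in place of an approximate projector.

\subsubsection{Transversality and counting}
The reproducing formula thickens the period to an integral over a tube. We bound the multiplicity with which the Hecke translates of this tube cover the automorphic quotient, in the spirit of \cite{BL,SV}. The idea of gaining by averaging over the center of $H$ is from \cite{N2}; see \cite{Mar,HN1} for related volume bounds. We identify $HZ\backslash\GL_n$, where $Z$ is the center, with the variety of rank one idempotents. Transversality then becomes a statement about the function $ae^t+be^{-t}$, and the counting problem concerns pairs of lattice vectors rather than matrices. The better exponent comes from this count and from a shorter amplifier.

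\subsection{Organization}
After the preliminaries of \S\ref{sec:prelim}, Part \ref{part:1} states three auxiliary theorems and deduces Theorem \ref{thm:main} from them. Part \ref{part:2} proves those theorems, in three mutually independent sections.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We assume \eqref{eq:upg} and $n\ge 2$. Implied constants may depend on $n$, $c_0$, $C_0$ and the small positive number $\eps$, whose value may change from line to line.

Set $r=n-1$ and $G=\GL_n$, and embed $H=\GL_r$ in $G$ as the upper left block. Let $Z$ be the center of $G$, let $N$ be the upper triangular unipotent subgroup, and set $N_H=N\cap H$. Let $Q$ be the \emph{lower} triangular Borel subgroup of $H$, with modulus character $\delta_Q(b)=\prod_{i<j\le r}|b_{jj}/b_{ii}|$. Write
\[
[H]=H(\Q)\backslash H(\A),\qquad [\bar G]=Z(\A)G(\Q)\backslash G(\A).
\]
Put $K_p=G(\Z_p)$ and $K_\infty=\mathrm O(n)$. Haar measures are fixed, and at finite places they give volume one to the integral points. Right translation is denoted by $R$.

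The standard column vectors are $e_j$, the matrix units are $E_{ij}$, and $E:=E_{nn}$. Real vectors and matrices carry the Euclidean norm $|\cdot|$ of their entries.

\subsection{Standard $L$-functions}
We have
\begin{gather}
L(\pi,\tfrac12)\ll (qT^n)^{1/4+\eps},\qquad L(\pi,\tfrac12+s)\ll (qT)^{O(1)}\quad(|s|\le1),\label{eq:convex}\\
\prod_{p\nmid q}L(\pi_p\times\tilde\pi_p,1+\eps)\ll (qT)^\eps.\label{eq:li}
\end{gather}
The first line is the convexity bound \cite[Chapter 5]{IK}, and the second follows from \cite[Theorem 2]{Li}. The convexity bound already gives Theorem \ref{thm:main} when $T$ is bounded or $q>T$. \emph{We therefore assume from now on that $T$ is sufficiently large and that $q\le T$.}

Let $\{\lambda_1,\dots,\lambda_n\}$ be the infinitesimal character of $\pi_\infty$. By unitarity, this multiset is stable under $\lambda\mapsto-\bar\lambda$. The representation $\pi_\infty$ is induced from characters $\mathrm{sgn}^a|\cdot|^u$ with $a\in\{0,1\}$ and from twists by $|\det|^u$ of discrete series of weight $k$, where always $|\Re u|<\frac12$ \cite[Appendix]{RS}. A factor of the first kind contributes $u$ to the $\lambda_j$ and $u+a$ to the $t_j$. A factor of the second kind contributes $u\pm\frac{k-1}2$ to the $\lambda_j$ and $u+\frac{k\mp1}2$ to the $t_j$. After reordering, we thus have
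\begin{equation}\label{eq:lambda}
|\lambda_j|=|t_j|+O(1)\asymp T.
\end{equation}

\subsection{Whittaker models}\label{sec:whit}
We refer to \cite{Co} for the general theory. Let $\psi$ be the standard nondegenerate character of $N(\Q)\backslash N(\A)$, so that $\psi(u)=\exp(2\pi i\sum_j u_{j,j+1})$ on $N(\R)$. Let $\mathcal W_v$ be the space of smooth vectors in the $\psi$-Whittaker model of $\pi_v$. By \cite{Be,Ba}, the formula
\begin{equation}\label{eq:norm}
\|W\|^2=\int_{N_H(\Q_v)\backslash H(\Q_v)}|W(h)|^2\,dh
\end{equation}
defines a $G(\Q_v)$-invariant norm on $\mathcal W_v$. By \cite[Proposition 5]{J}, every smooth function on $H(\R)$ that transforms on the left under $N_H(\R)$ by $\psi$, and is compactly supported modulo $N_H(\R)$, is the restriction of an element of $\mathcal W_\infty$.

Let $W_p\in\mathcal W_p$ be the essential vector, with $W_p(1)=1$. It is invariant under the elements of $K_p$ whose last row is congruent to $(0,\dots,0,1)$ modulo $q$. For $\nu\in\Z^r$, put $p^\nu=\diag(p^{\nu_1},\dots,p^{\nu_r})$. Then $W_p(p^\nu)=0$ unless $\nu_1\ge\dots\ge\nu_r\ge0$. With $S_\nu$ the Schur polynomial and each $\Re s_j$ large, we have \cite{JPSS,Mat}
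\begin{equation}\label{eq:ess}
\sum_\nu W_p(p^\nu)\,\delta_Q^{1/2}(p^\nu)\,S_\nu(p^{-s_1},\dots,p^{-s_r})=\prod_{j=1}^rL(\pi_p,\tfrac12+s_j).
\end{equation}
For every $p$, we may write $L(\pi_p,s)=\prod_{i\le n}(1-\alpha_{p,i}p^{-s})^{-1}$ with \cite{RS,MS}
\begin{equation}\label{eq:lrs}
|\alpha_{p,i}|\le p^{1/2-1/(n^2+1)}.
\end{equation}

For $W\in\mathcal W_\infty$, let $\varphi_W\in\pi$ be the cusp form with Whittaker function $W\prod_pW_p$. The map $W\mapsto\varphi_W$ is continuous and $G(\R)$-equivariant. The function $h\mapsto\varphi_W(hg)$ decays rapidly on $[H]$, locally uniformly in $g\in G(\A)$. Let $K_0(q)\le G(\hat\Z)$ be the subgroup with last row congruent to $(0,\dots,0,*)$ modulo $q$. The group $J:=Z(\A)K_0(q)$ acts on all the $\varphi_W$ through one unitary character $\chi$, which is trivial on $H(\hat\Z)$.

\subsection{Eisenstein series}\label{sec:eis}
Let $\mathcal I$ be the space of smooth functions $f$ on $H(\R)$ with $f(bh)=\delta_Q^{1/2}(b)f(h)$ for $b\in Q(\R)$. We give it the norm of $L^2(\mathrm O(r))$, which is a constant multiple of the norm of $L^2(N_H(\R))$. For $f\in\mathcal I$ and $s\in\mathbb C^r$, set
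\[
f_s(bk)=\delta_Q^{1/2}(b)\prod_j|b_{jj}|^{s_j}f(k_\infty)\qquad(b\in Q(\A),\ k\in \mathrm O(r)H(\hat\Z)).
\]
Let $\Eis_s(h)=\sum_{\gamma\in Q(\Q)\backslash H(\Q)}f_s(\gamma h)$, continued meromorphically. Near $(i\R)^r$, this is a holomorphic family of functions of moderate growth. Put
\[
\mathcal D=\{s\in(i\R)^r:\ |s_j|\le 1/n\text{ for all }j\},
\]
with Lebesgue measure. For a continuous function $\xi$ on $\mathcal D$, put $\Psi_\xi=\int_{\mathcal D}\xi(s)\Eis_s\,ds$. Langlands' spectral theory gives
\begin{equation}\label{eq:planch}
\|\Psi_\xi\|_{L^2([H])}\ll\|f\|\,\|\xi\|_{L^2(\mathcal D)}.
\end{equation}
See \cite[Theorem 7.2]{Ar}, and \cite{La} for the passage to smooth sections. (The usual statement is an isometry on Weyl-equivariant data. Symmetrizing the data does not change the wave packet or increase the norm of the data.)

Suppose that $W\in\mathcal W_\infty$ and that $Wf$ has compact support on $H(\R)$. The Rankin--Selberg unfolding, the Casselman--Shalika formula \cite{CS} and \eqref{eq:ess} give
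\begin{equation}\label{eq:unfold}
I(s):=\int_{[H]}\varphi_W\Eis_s=\frac{\prod_jL(\pi,\frac12+s_j)}{\prod_{i<j}\zeta(1+s_j-s_i)}\int_{H(\R)}W(h)f_s(h)\,dh.
\end{equation}
Indeed, when the $\Re s_j$ and the $\Re(s_{j+1}-s_j)$ are large, the period unfolds to the integral over $N_H(\A)\backslash H(\A)$ of $W\prod_pW_p$ against $\int_{N_H(\A)}f_s(uh)\psi(u)\,du$. This factors as stated, and the general case follows by continuation.

\subsection{Hecke operators}\label{sec:hecke}
For $\nu\in\Z^m$, let $\theta_{p,\nu}$ be the characteristic function of $\GL_m(\Z_p)p^\nu\GL_m(\Z_p)$ multiplied by $p^{-\frac12\sum_{i<j}|\nu_i-\nu_j|}$. Its Satake transform is the Hall--Littlewood polynomial $P_\nu(x;1/p)$. The coefficients of these polynomials, and their structure constants, are polynomials in $1/p$ that do not otherwise depend on $p$ \cite[Chapters III and V]{Mac}. We use two consequences.
\begin{enumerate}[(a)]
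\item The eigenvalue of $\theta_{p,\nu}$ on the spherical vector of a representation induced from unitary unramified characters is $O_\nu(1)$.
\item The convolution $\theta_{p,\nu}*\theta_{p,\nu'}$ is a linear combination, with coefficients $O_{\nu,\nu'}(1)$, of operators $\theta_{p,\nu''}$ with $\nu''$ in a finite set independent of $p$.
\end{enumerate}
For $m=n$, put $\nu^{(1)}=(1,0,\dots,0)$ and $\nu^{(2)}=(1,0,\dots,0,-1)$. Counting sublattices of index $p$ gives
\begin{equation}\label{eq:hecke}
\theta_{p,\nu^{(1)}}*\theta_{p,-\nu^{(1)}}=\theta_{p,\nu^{(2)}}+(1+p^{-1}+\dots+p^{-r})\,\theta_{p,0}.
\end{equation}

\subsection{Lattices and heights}
Let $\Lambda$ be a lattice of row vectors in $\R^n$, with successive minima $m_1\le\dots\le m_n$. Let $\Lambda^*$ be the dual lattice of column vectors, with minima $m_i^*$. Write $\mathcal N(\Lambda,\rho)$ for the number of lattice vectors of length at most $\rho$. Then \cite[Chapter VIII]{Ca}, \cite{He}
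\begin{equation}\label{eq:mink}
\prod_im_i\asymp\covol(\Lambda),\qquad m_i^*\asymp \frac1{m_{n+1-i}},\qquad \mathcal N(\Lambda,\rho)\ll\prod_i\max\Bigl(1,\frac\rho{m_i}\Bigr).
\end{equation}
We define the height of $\Lambda$ by
\begin{equation}\label{eq:ht}
\htt(\Lambda):=\frac{\covol(\Lambda)}{m_1^n}+\frac{\covol(\Lambda^*)}{(m_1^*)^n}\asymp\prod_i\frac{m_i}{m_1}+\prod_i\frac{m_n}{m_i}\ge1.
\end{equation}
For $x=x_\infty x_f\in G(\A)$, set
\[
\Lambda(x)=\{wx_\infty:\ w\in\Q^n,\ wx_f\in\hat\Z^n\},\qquad \htt(x)=\htt(\Lambda(x)).
\]
Thus $\htt$ is a function on $[\bar G]$. The inverse transpose $x\mapsto x^{-\top}$ exchanges the two terms in its definition.

\part{Division of the argument}\label{part:1}

\section{Construction of test vectors: statement}

Call $\tau\in M_n(\R)$ \emph{admissible} if
\[
\tau e_j=e_{j+1}\quad(1\le j<n),\qquad |\tau|\ll1,\qquad|\det\tau|\gg1.
\]
Such matrices lie in a compact subset of $G(\R)$ that depends only on $n,c_0,C_0$. For $b=(x,y)\in\R^r\times\R^r$ and $0<c\le1$, set
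\[
\sigma(b)=\exp\Bigl(\sum_{j=1}^rx_jE_{jn}\Bigr)\exp\Bigl(\sum_{j=1}^ry_j\tau^j\Bigr),\qquad B_c=[0,cT^{-1/2}]^r\times[0,c]^r.
\]
Call $W\in\mathcal W_\infty$ \emph{controlled} if $\|\pi(X_1\cdots X_m)W\|\ll T^m$ for all $0\le m\le n^2$ and all matrix units $X_1,\dots,X_m$.

\begin{theorem}\label{thm:vector}
There exist an admissible $\tau$, a vector $W\in\mathcal W_\infty$ and a section $f\in\mathcal I$ with $\|f\|\ll1$ for which the following hold.
\begin{enumerate}[(i)]
\item The function $Wf$ has compact support on $H(\R)$, and
\[
\Bigl|\int_{H(\R)}W(h)f_s(h)\,dh\Bigr|\gg T^{-r^2/4}\qquad(s\in\mathcal D).
\]
\item For each $0<c\le 1$, there are controlled vectors $W^{(i)}$ and continuous functions $\omega_i$ on $B_c$ with $|\omega_i|\le1$, indexed by $1\le i\le4^r$, such that
\[
W=\sum_i\frac1{\vol(B_c)}\int_{B_c}\omega_i(b)\,\pi(\sigma(b))W^{(i)}\,db.
\]
\end{enumerate}
\end{theorem}

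\section{Growth bounds for cusp forms: statement}

\begin{theorem}\label{thm:growth}
If $W\in\mathcal W_\infty$ is controlled, then $\int_{[\bar G]}|\varphi_W|^2\,\htt\ll T^\eps$.
\end{theorem}

\section{The multiplicity bound: statement}

Let $\tau$ be admissible. The centralizer of $E$ in $G$ is $HZ$. Hence $g\mapsto g^{-1}Eg$ identifies $H(\R)Z(\R)\backslash G(\R)$ with the manifold $\mathcal P$ of rank one idempotents in $M_n(\R)$, which has dimension $2r$. Define a linear map $\mu:M_n(\R)\to\R^n$ and, for $\eta>0$, a subset $\mathcal S$ of $\mathcal P$ by
\[
\mu(X)=\bigl(\tr(\tau^kX)\bigr)_{0\le k\le r},\qquad
\mathcal S=\{\Pi\in\mathcal P:\ |\Pi-E|\le\eta,\ |\mu(\Pi-E)|\le T^{-1/2}\}.
\]
Let $1\le L\le T$. Let $\mathcal X$ be the set of $x\in G(\A)$ such that
\begin{equation}\label{eq:X}
x_\infty^{-1}Ex_\infty\in\mathcal S\quad\text{and}\quad m\,x_f^{-1}Ex_f\in M_n(\hat\Z)\ \text{ for some integer }1\le m\le4L^2.
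\end{equation}
This set is left invariant under $H(\A)Z(\A)$. Its quotient by $H(\Q)Z(\A)$ maps to $[\bar G]$ with fibers of cardinality
\[
M(x):=\#\{\gamma\in H(\Q)Z(\Q)\backslash G(\Q):\ \gamma x\in\mathcal X\}.
\]
This number is finite, since it counts rational matrices $\gamma^{-1}E\gamma$ of bounded size and denominator. Finally, let $z_t=\exp(t(1-E))$, which is central in $H(\R)$.

\begin{theorem}\label{thm:mult}
There are $\eta>0$ and $0<c\le 1$, depending only on $n,c_0,C_0$, with the following properties.
\begin{enumerate}[(i)]
\item The map $b\mapsto\sigma(b)^{-1}E\sigma(b)$ sends $B_c$ injectively into $\mathcal S$. It pulls the invariant measure on $\mathcal P$ back to $\kappa(b)\,db$, with $\kappa(b)\asymp1$.
\item For every $x\in\mathcal X$,
\[
\int_0^1\frac{M(z_tx)}{\htt(z_tx)}\,dt\ll1+T^{-1/2+\eps}L^{2n}.
\]
\end{enumerate}
\end{theorem}

\section{Reduction of the proof}

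In this section we deduce Theorem \ref{thm:main}. We take $\tau,W,f$ from Theorem \ref{thm:vector} and $\eta,c$ from Theorem \ref{thm:mult}, and we set
\[
L=T^{1/(4n)}.
\]

\subsection{Reduction to a period bound}

\begin{proposition}\label{prop:period}
For every continuous function $\xi$ on $\mathcal D$,
\[
\Bigl|\int_{[H]}\varphi_W\Psi_\xi\Bigr|^2\ll q^r\,T^{r/2+\eps}L^{-1}\,\|\xi\|_{L^2(\mathcal D)}^2.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:period}]
Take $\xi=\bar I$, with $I$ as in \eqref{eq:unfold}. We obtain $\int_{\mathcal D}|I|^2\ll q^rT^{r/2+\eps}L^{-1}$. Consider the entire function
\[
\mathcal L(s)=\prod_{i<j}(s_j-s_i)\prod_{j=1}^rL(\pi,\tfrac12+s_j).
\]
Since $\zeta(1+z)\ll1/|z|$ for $|z|\le1$, it follows from \eqref{eq:unfold} and Theorem \ref{thm:vector}(i) that
\[
\int_{\mathcal D}|\mathcal L|^2\ll T^{r^2/2}\int_{\mathcal D}|I|^2\ll q^rT^{rn/2+\eps}L^{-1}.
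\]
By \eqref{eq:convex}, we have $\mathcal L\ll T^{O(1)}$ on the unit polydisc. The set $\mathcal D$ lies in the polydisc of radius $\frac12$. So for a suitable $d\asymp\log T$, the Taylor polynomial $\mathcal L_d$ of degree $d$ in each variable satisfies $\mathcal L_d=\mathcal L+O(1)$ on $\mathcal D$.

The coefficient of $s_2s_3^2\cdots s_r^{r-1}$ in $\mathcal L_d$ is $L(\pi,\frac12)^r$. Expanding $\mathcal L_d$ in Legendre polynomials shows that this coefficient is $\ll d^{O(1)}\|\mathcal L_d\|_{L^2(\mathcal D)}$. Hence $|L(\pi,\frac12)|^{2r}\ll q^rT^{rn/2+\eps}L^{-1}$, that is,
\[
L(\pi,\tfrac12)\ll q^{1/2}\,T^{\frac n4-\frac1{8nr}+\eps}=q^{1/2}\,T^{(1-\delta_n^\flat)n/4+\eps}.\qedhere
\]
\end{proof}

The rest of this section proves Proposition \ref{prop:period}.

\subsection{Thickening the period}
By Theorem \ref{thm:vector}(ii), it is enough to prove the same bound for $|\mathcal J|^2$, where
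\[
\mathcal J=\frac1{\vol(B_c)}\int_{B_c}\omega(b)\int_{[H]}\varphi(h\sigma(b))\Psi_\xi(h)\,dh\,db.
\]
Here $|\omega|\le1$, and $\varphi$ is the cusp form attached to a controlled vector.

Let $\mathcal Y=H(\Q)Z(\A)\backslash G(\A)$. Define a function $F_\xi$ on $G(\A)$, supported on $H(\A)\sigma(B_c)J$, by
\[
F_\xi(h\sigma(b)j)=\frac{\omega(b)\,\Psi_\xi(h)\,\chi(j)^{-1}}{\vol(K_0(q))\vol(B_c)\,\kappa(b)}\qquad(h\in H(\A),\ b\in B_c,\ j\in J).
\]
This is well defined. Indeed, the product $h\sigma(b)j$ determines $b$, by Theorem \ref{thm:mult}(i). It then determines $h$ and $j$ up to $H(\A)\cap J=H(\hat\Z)$, which fixes $\Psi_\xi$ and lies in the kernel of $\chi$.

For right $J$-invariant functions on $\mathcal Y$ with this support, the invariant integral is $\vol(K_0(q))\int_{B_c}\int_{[H]}(\cdots)\,dh\,\kappa(b)\,db$. Therefore
\begin{equation}\label{eq:thick}
\mathcal J=\int_{\mathcal Y}\varphi F_\xi,\qquad \langle F_{\xi_1},F_{\xi_2}\rangle_{\mathcal Y}=C\,\langle\Psi_{\xi_1},\Psi_{\xi_2}\rangle_{[H]},
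\end{equation}
where $C$ does not depend on $\xi_1,\xi_2$ and satisfies
\begin{equation}\label{eq:C}
0\le C\ll\frac1{\vol(K_0(q))\vol(B_c)}\ll q^r\,T^{r/2+\eps}.
\end{equation}

\subsection{The amplifier}
We use the amplifier of Iwaniec--Sarnak \cite{IS}, in the form suggested by \eqref{eq:hecke}; see \cite{HRR} for $n=3$. Let $\mathbb P$ be the set of primes $p\in[L,2L]$ that do not divide $q$. Since $q\le T=L^{4n}$, we have $\#\mathbb P\gg L/\log L$.

Let $p\in\mathbb P$, and let $\lambda$ be the eigenvalue of $\theta_{p,\nu^{(1)}}$ on $\varphi$. By \eqref{eq:hecke} and unitarity, the eigenvalue of $\theta_{p,\nu^{(2)}}$ is real and at most $|\lambda|^2-1$. So we may choose $\nu_p\in\{\nu^{(1)},\nu^{(2)}\}$ such that the eigenvalue $\lambda(p)$ of $\theta_{p,\nu_p}$ satisfies $|\lambda(p)|\ge\frac12$. Set
\[
F_\xi^\sharp=\frac1{\#\mathbb P}\sum_{p\in\mathbb P}\lambda(p)^{-1}R(\theta_{p,-\nu_p})F_\xi.
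\]
We have $\theta_{p,-\nu}(g)=\theta_{p,\nu}(g^{-1})$. Moving the Hecke operators onto $\varphi$ therefore gives
\begin{equation}\label{eq:amp}
\mathcal J=\int_{\mathcal Y}\varphi F_\xi^\sharp.
\end{equation}
The integrals involved converge absolutely, by the rapid decay recalled in \S\ref{sec:whit}.

\begin{lemma}\label{lem:amp}
The function $F_\xi^\sharp$ is supported on $\mathcal X$, and
\[
\int_{\mathcal Y}|F_\xi^\sharp|^2\ll q^r\,T^{r/2+\eps}L^{-1}\|\xi\|^2.
\]
\end{lemma}

\begin{proof}
If $F_\xi^\sharp(x)\ne0$, then $x\in H(\A)\sigma(B_c)J\,K_pp^{\nu_p}K_p$ for some $p\in\mathbb P$. Conjugation by $p^{\nu_p}$ introduces denominators dividing $p^2$. Together with Theorem \ref{thm:mult}(i), this shows that \eqref{eq:X} holds with $m=p^2$.

For the norm, we compute $R(\theta_{p,\nu})F_\xi$ on the set $H(\A)\sigma(B_c)J$. Only the cosets $p^khK_p$, with $k\in\Z$ and $h\in H(\Q_p)/H(\Z_p)$, contribute, and these are distinct. Such a coset lies in $K_pp^\nu K_p$ precisely when $k$ is an entry of $\nu$ and $h\in H(\Z_p)p^{\nu[k]}H(\Z_p)$. Here $\nu[k]\in\Z^r$ is obtained by deleting one entry equal to $k$ and subtracting $k$ from the others. On that set, the effect of $R(\theta_{p,\nu})$ is thus to apply to $\Psi_\xi$ the Hecke operator
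\[
\sum_k\chi_p(p)^{-k}\,p^{-\frac12\sum_i|\nu_i-k|}\,\theta_{p,\nu[k]}
\]
on $H(\Q_p)$, where $k$ runs over the distinct entries of $\nu$. This operator multiplies $\xi(s)$ by its eigenvalue on $\Eis_s$. By \S\ref{sec:hecke}(a), that eigenvalue is $O_\nu(1)$, and it is $O_\nu(p^{-1/2})$ unless all entries of $\nu$ are equal. For a product of operators at two distinct primes, the same computation gives the product of the two eigenvalues.

Combining this with \eqref{eq:thick} and \eqref{eq:planch}, and with \S\ref{sec:hecke}(b) when $p=p'$, we obtain
\[
\bigl\langle R(\theta_{p',\nu_{p'}}*\theta_{p,-\nu_p})F_\xi,F_\xi\bigr\rangle\ll C\|\xi\|^2\cdot
\begin{cases}1&\text{if }p=p',\\ L^{-1}&\text{if }p\ne p'.\end{cases}
\]
Summing over $p$ and $p'$ gives $\int_{\mathcal Y}|F_\xi^\sharp|^2\ll C\|\xi\|^2(1/\#\mathbb P+1/L)$. We conclude by \eqref{eq:C}.
\end{proof}

\subsection{Completion of the proof}
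We have $M\ge1$ on $\mathcal X$. By \eqref{eq:amp} and Cauchy--Schwarz,
\[
|\mathcal J|^2\le\Bigl(\int_{\mathcal Y}1_{\mathcal X}\,|\varphi|^2\,\frac{\htt}{M}\Bigr)\Bigl(\int_{\mathcal Y}|F_\xi^\sharp|^2\,\frac M{\htt}\Bigr).
\]
By the definition of $M$, the first factor is at most $\int_{[\bar G]}|\varphi|^2\htt$. By Theorem \ref{thm:growth}, this is $\ll T^\eps$.

For the second factor, define $\xi'$ by
\[
\xi(s)=\xi'(s)\int_0^1e^{-t(s_1+\dots+s_r)}\,dt.
\]
For $s\in\mathcal D$, the integral has real part at least $\cos1>\frac12$, so $|\xi'|\le2|\xi|$. Since $z_t$ acts on $\Eis_s$ by $e^{t(s_1+\dots+s_r)}$, we have $\Psi_\xi(h)=\int_0^1\Psi_{\xi'}(z_t^{-1}h)\,dt$. Left translation by $z_t$ acts on $\mathcal Y$, preserves its measure, and commutes with the Hecke operators. Hence $F_\xi^\sharp(x)=\int_0^1F_{\xi'}^\sharp(z_t^{-1}x)\,dt$, and so
\[
\int_{\mathcal Y}|F_\xi^\sharp|^2\,\frac M{\htt}\le\int_{\mathcal Y}|F_{\xi'}^\sharp(x)|^2\int_0^1\frac{M(z_tx)}{\htt(z_tx)}\,dt\,dx.
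\]
Since $L^{2n}=T^{1/2}$, the inner integral is $\ll T^\eps$ for $x\in\mathcal X$, by Theorem \ref{thm:mult}(ii). Lemma \ref{lem:amp}, applied to $\xi'$, now gives
\[
|\mathcal J|^2\ll q^r\,T^{r/2+\eps}L^{-1}\|\xi\|^2.
\]
This proves Proposition \ref{prop:period}, and hence Theorem \ref{thm:main}, subject to the three auxiliary theorems. \qed

\part{Proofs of the auxiliary results}\label{part:2}

\section{Construction of test vectors: proofs}

Here we prove Theorem \ref{thm:vector}. All groups in this section are groups of real points.

\subsection{Rescaling}
Put $a_T=\diag(y^r,\dots,y,1)$ with $y=T/2\pi$. The map $W\mapsto\delta_Q^{1/2}(a_T)W(a_T\,\cdot)$ identifies $\mathcal W_\infty$ with the Whittaker model $\mathcal W^T$ for the character
\[
\psi_T(u)=\exp\Bigl(iT\sum_ju_{j,j+1}\Bigr).
\]
It is $G$-equivariant and preserves the norm \eqref{eq:norm}. For imaginary $s$, it also preserves $|\int_HWf_s|$. So we may work in $\mathcal W^T$.

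Set $\hbar=1/(iT)$. Write $\hat X=\hbar\,\pi(X)$ for $X\in M_n(\R)$, and $e_{ij}=\hat E_{ij}$. The functional $\ell(W)=W(1)$ on $\mathcal W^T$ satisfies
\begin{equation}\label{eq:ell}
\ell\circ e_{ij}=1_{j=i+1}\,\ell\qquad(i<j).
\end{equation}

The polynomial $P(u)=\prod_j(u+\hbar\lambda_j)$ has real coefficients. By \eqref{eq:lambda}, these are $O(1)$, and $|P(0)|\asymp1$. Let $\tau$ be the matrix with $\tau e_j=e_{j+1}$ for $j<n$ whose last column is determined by
\begin{equation}\label{eq:tau}
P(u)=\det(u+\tau)=u^n+\sum_{j=1}^n(-1)^{n-j}\tau_{jn}u^{j-1}.
\end{equation}
Then $\tau$ is admissible.

\subsection{The Capelli identity and the Whittaker functional}
Put $\rho_i=\frac{n+1}2-i$ and $a_{ij}=e_{ij}+1_{i=j}(u-\hbar\rho_i)$. The Capelli determinant is central, and its eigenvalue on $\mathcal W^T$ is given by
\begin{equation}\label{eq:capelli}
\sum_{w\in S_n}\mathrm{sgn}(w)\,a_{1,w(1)}a_{2,w(2)}\cdots a_{n,w(n)}=P(u).
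\end{equation}
See \cite{HU}. This row determinant is obtained from the usual column determinant by the automorphism $E_{ij}\mapsto-E_{ji}$. The normalization can be checked on a lowest weight vector.

By a \emph{$Q$-polynomial} we mean a noncommutative polynomial in the $e_{kl}$ with $l\le k<n$, of degree $O(1)$ and with coefficients $O(1)$.

\begin{lemma}\label{lem:ell}
For all $i$ and $j$, we have $\ell\circ e_{ij}=\ell\circ p_{ij}$ for some $Q$-polynomial $p_{ij}$ with constant term $\tr(\tau E_{ij})+O(1/T)$.
\end{lemma}

\begin{proof}
Note that $\tr(\tau E_{ij})=\tau_{ji}$. For $i<j$, use \eqref{eq:ell}. For $j\le i<n$, take $p_{ij}=e_{ij}$. It remains to treat the last row.

Let $i<j$, and let $Y$ be a product of operators $e_{kl}$ with $k<i$. For $k<i$ and any $m$, we have $[e_{kl},e_{mj}]=\hbar\,1_{l=m}\,e_{kj}$. Hence $Ye_{ij}-e_{ij}Y$ is a sum of terms that begin with some $e_{kj}$ with $k<i$. Since $j-k\ge2$, such terms are killed by $\ell$. Thus
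\[
\ell\circ Ye_{ij}=1_{j=i+1}\,\ell\circ Y.
\]
After composing \eqref{eq:capelli} with $\ell$, we may therefore replace each $a_{ij}$ with $i<j$ by the scalar $1_{j=i+1}$.

The resulting matrix has ones on the superdiagonal and zeros above it. Let $D_k(u)$ be the row determinant of its upper left $k\times k$ block, with $D_0=1$. For $k<n$, this is monic of degree $k$ in $u$, and its coefficients are $Q$-polynomials involving only indices at most $k$. In particular, $D_{j-1}(u)$ commutes with $e_{nj}$. Setting all the $e_{kl}$ equal to zero turns $D_k(u)$ into $\prod_{i\le k}(u-\hbar\rho_i)$, which is $u^k+O(1/T)$ coefficientwise.

In a nonzero term of the determinant with $w(n)=j$, we must have $w(i)=i+1$ for $j\le i<n$. Expansion along the last row thus gives
\[
\sum_{j=1}^n(-1)^{n-j}\,\ell\circ e_{nj}D_{j-1}(u)=\ell\circ\bigl(P(u)-(u-\hbar\rho_n)D_{n-1}(u)\bigr).
\]
Compare the coefficients of $u^{j-1}$ for $j=n,n-1,\dots,1$. This expresses $\ell\circ e_{nj}$ in the form
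\[
\ell\circ p_j+\sum_{k>j}\ell\circ e_{nk}\,p'_{jk},
\]
where $p_j$ and $p'_{jk}$ are $Q$-polynomials. The constant term of $p_j$ is $\tau_{jn}+O(1/T)$, by \eqref{eq:tau}, and that of $p'_{jk}$ is $O(1/T)$. We may therefore define $p_{nj}=p_j+\sum_{k>j}p_{nk}p'_{jk}$ by descending induction on $j$.
\end{proof}

\subsection{Bump functions in the Kirillov model}
Let $\mathcal B$ be the space of smooth functions on the Lie algebra of $Q$ that are supported in the unit ball. The multiplication map $N_H\times Q\to H$ is an open embedding whose image has full measure. By \S\ref{sec:whit}, for each $\beta\in\mathcal B$ there is thus a vector $W[\beta]\in\mathcal W^T$ that vanishes on $H\setminus N_HQ$ and satisfies
\[
W[\beta](b)=T^{\dim(Q)/4}\,\beta\bigl(T^{1/2}(b-1)\bigr)\qquad(b\in Q).
\]
Up to a constant, \eqref{eq:norm} is the integral of $|W|^2$ against right Haar measure on $Q$. So a vector is determined by its restriction to $Q$, and $\|W[\beta]\|\ll\|\beta\|_\infty$.

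Call an operator on $\mathcal W^T$ \emph{tame} if it sends each $W[\beta]$ to some $W[\beta']$, with $\beta'\in\mathcal B$ and $\|\beta'\|_{C^m}\ll_m\|\beta\|_{C^{m+O(1)}}$ for all $m$. A polynomial of bounded degree, with bounded coefficients, in boundedly many tame operators is tame. Set
\[
A_X=T^{1/2}\bigl(\hat X-\tr(\tau X)\bigr).
\]

\begin{lemma}\label{lem:tame1}
If $|X|\ll1$, then $A_X$ is tame. In particular, $\hat X$ is tame.
\end{lemma}

\begin{proof}
Let $W=W[\beta]$ and $b=1+T^{-1/2}x\in Q$. By Lemma \ref{lem:ell},
\[
(\hat XW)(b)=\ell\bigl(\pi(b)\hat XW\bigr)=\sum_{i,j}(bXb^{-1})_{ij}\,\ell\bigl(p_{ij}\pi(b)W\bigr).
\]
For $Y_1,\dots,Y_k$ in the Lie algebra of $Q$, we have
\[
\ell\bigl(\hat Y_1\cdots\hat Y_k\pi(b)W\bigr)=\hbar^k\,\partial_{y_1}\cdots\partial_{y_k}W\bigl(e^{y_1Y_1}\cdots e^{y_kY_k}b\bigr)\big|_{y=0}.
\]
This involves only the restriction of $W$ to $Q$, and it vanishes unless $|x|\le1$. In the coordinate $x$, the vector field $b\mapsto Yb$ is $T^{1/2}Y(1+T^{-1/2}x)$. So a monomial of degree $k$ acts on $\beta$ as $T^{-k/2}$ times a differential operator whose coefficients, with all their derivatives, are $O(1)$ for $|x|\le1$. The function $T^{1/2}(bXb^{-1}-X)$ of $x$ satisfies the same bounds.

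It follows that $\hat X$ acts on $\beta$ as the scalar $\sum_{i,j}X_{ij}\tau_{ji}=\tr(\tau X)$, plus $T^{-1/2}$ times a differential operator of order $O(1)$ with such coefficients.
\end{proof}

In the directions that commute with $\tau$, a further factor $T^{1/2}$ can be gained.

\begin{lemma}\label{lem:tame2}
For $0\le k\le r$, the operator $T^{1/2}A_{\tau^k}$ is tame.
\end{lemma}

\begin{proof}
Substitute $a_{ij}=(u+\tau)_{ji}+T^{-1/2}A_{E_{ij}}-1_{i=j}\hbar\rho_i$ into \eqref{eq:capelli} and expand. By Lemma \ref{lem:tame1}, we obtain
\[
P(u)=\det(u+\tau)+T^{-1/2}A_{\adj(u+\tau)}+T^{-1}U(u),
\]
where $\adj$ denotes the adjugate and $U(u)$ is a polynomial in $u$ with tame coefficients. Since $P(u)=\det(u+\tau)$, the coefficients of $T^{1/2}A_{\adj(u+\tau)}$ are tame.

By Cayley--Hamilton, the coefficient of $u^{r-k}$ in $\adj(u+\tau)$ has the form $(-\tau)^k+\sum_{l<k}O(1)\tau^l$. The lemma follows by induction on $k$.
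\end{proof}

\subsection{The local zeta integral}
We now choose the vectors. Let $c_1>0$ be a small constant, depending only on $n$. Fix a smooth function $\beta\ge0$ on $M_r(\R)$ that is supported on $|x|\le c_1$ and equals $1$ near $0$. Let $W=W[\beta]$. Let $f\in\mathcal I$ be supported on $QN_H$ and given there by
\[
f(bu)=\delta_Q^{1/2}(b)\,T^{\dim(N_H)/4}\,\beta\bigl(T^{1/2}(u-1)\bigr)\,\psi_T(u)^{-1}.
\]
Then $\|f\|^2\asymp\int_{N_H}|f|^2\ll1$.

\begin{proof}[Proof of Theorem \ref{thm:vector}(i)]
Suppose that $W(h)f(h)\ne0$. Then $h=ub=b'u'$ with $u,u'\in N_H$ and $b,b'\in Q$, where $b$ and $u'$ are $1+O(c_1T^{-1/2})$. Hence $b'^{-1}u=u'b^{-1}$ is $1+O(c_1T^{-1/2})$. The map $Q\times N_H\to H$ is injective and a local diffeomorphism, so the same estimate holds for $b'$ and $u$. This proves the compactness of the support.

Comparing the entries above the diagonal in $ub=b'u'$ gives $u-u'=O(c_1^2/T)$. Therefore $\psi_T(u)\psi_T(u')^{-1}=1+O(c_1^2)$. We also have $f_s(h)=f(h)(1+O(T^{-1/2}))$ for $s\in\mathcal D$. If $c_1$ is small enough, it follows that $\Re(Wf_s)\ge\frac12|Wf|$ everywhere on $H$.

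Finally, $|Wf|\gg T^{r^2/4}$ on a ball of radius $\gg T^{-1/2}$ about the identity. Such a ball has volume $\gg T^{-r^2/2}$.
\end{proof}

\subsection{The reproducing formula}

\begin{proof}[Proof of Theorem \ref{thm:vector}(ii)]
For $1\le j\le r$, put $X_j=cT^{-1/2}E_{jn}$ and $X_{r+j}=c\tau^j$. By Lemmas \ref{lem:tame1} and \ref{lem:tame2}, the operators
\[
V_j:=\pi(X_j)-iT\tr(\tau X_j)=iT^{1/2}A_{X_j}\qquad(1\le j\le 2r)
\]
are tame. Write $e^{yV_j}$ for $e^{-iyT\tr(\tau X_j)}\pi(\exp(yX_j))$. For any smooth vector $W'$, integrating the derivative of $(y-1)e^{yV_j}W'$ over $[0,1]$ gives
\[
W'=\int_0^1e^{yV_j}\bigl(1+(y-1)V_j\bigr)W'\,dy.
\]
We apply this for $j=1,\dots,2r$ in turn, each time to the innermost vector, and obtain
\[
W=\int_{[0,1]^{2r}}e^{y_1V_1}\cdots e^{y_{2r}V_{2r}}\bigl(1+(y_{2r}-1)V_{2r}\bigr)\cdots\bigl(1+(y_1-1)V_1\bigr)W\,dy.
\]
The product of exponentials is $\pi(\sigma(b))$ times a scalar of modulus one, where $b$ is the image of $y$ under the coordinatewise rescaling $[0,1]^{2r}\to B_c$. Multiplying out the remaining factors gives $4^r$ terms. Each is a function of $y$ bounded by $1$, times a vector $W^{(i)}=V_{j_k}\cdots V_{j_1}W$. These vectors are controlled, because the $V_j$ and the $e_{kl}$ are tame.
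\end{proof}

\section{Growth bounds for cusp forms: proofs}

Here we prove Theorem \ref{thm:growth}. Write $W_\infty=W$ and $\varphi=\varphi_W$.

\subsection{Norms of essential vectors}
We first check that
\begin{equation}\label{eq:Wp}
\|W_p\|\ll1.
\end{equation}
We have $\|W_p\|^2=\sum_\nu|W_p(p^\nu)|^2\delta_Q(p^\nu)$. The Schur polynomials are orthonormal as functions on the unitary group $\mathrm U(r)$. So by \eqref{eq:ess}, $\|W_p\|^2$ is the mean square over $\mathrm U(r)$ of $\prod_{i,j}(1-\alpha_{p,i}p^{-1/2}x_j)^{-1}$, where the $x_j$ are the eigenvalues. By \eqref{eq:lrs}, this function is $O(1)$.

\subsection{Duality}
Let $\htt_1$ denote the first term in the definition \eqref{eq:ht}. We will prove that
\begin{equation}\label{eq:ht1}
\int_{[\bar G]}|\varphi|^2\,\htt_1\ll T^\eps
\end{equation}
using only the following properties of the local components of $\varphi$:
\begin{itemize}
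\item $W_\infty$ is controlled;
\item for $p\nmid q$, the vector $W_p$ is spherical and $W_p(1)=1$;
\item for $p\mid q$, the vector $W_p$ satisfies \eqref{eq:Wp} and is invariant under the principal congruence subgroup of level $q$.
\end{itemize}

This suffices, for the following reason. Let $w_0$ be the antidiagonal permutation matrix. The form $\overline{\varphi(g^{-\top})}$ has local components $(\iota W_v)(g):=\overline{W_v(w_0g^{-\top})}$. Composing $\pi_v$ with the inverse transpose gives its contragredient, which is its complex conjugate. So $\iota$ is an antilinear involution of $\mathcal W_v$, and $\iota\,\pi(g)=\pi(g^{-\top})\,\iota$. It must multiply the invariant norm by a constant, and that constant is $1$ because $\iota^2=1$. Thus $\iota$ preserves the three properties above. Applying \eqref{eq:ht1} to $\overline{\varphi(g^{-\top})}$ then bounds the contribution of the second term in \eqref{eq:ht}.

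\subsection{Rankin--Selberg unfolding}
Since $\htt_1\gg1$, we have
\[
\htt_1(x)\ll\mathcal E(x):=\sum_{w\in\Lambda(x)\text{ primitive}}\Bigl(\frac{\covol(\Lambda(x))}{|w|^n}\Bigr)^{1+\eps}.
\]
The function $\mathcal E$ is the spherical mirabolic Eisenstein series, in its range of absolute convergence. The Rankin--Selberg unfolding \cite[\S4]{JS} gives
\[
\int_{[\bar G]}|\varphi|^2\mathcal E\ll\prod_vI_v,\qquad I_v=\int_{K_v}\int_{N_H(\Q_v)\backslash H(\Q_v)}|W_v(hk)|^2\,|\det h|_v^\eps\,dh\,dk.
\]
Without the factor $|\det h|_v^\eps$, the integral $I_v$ would equal $\|W_v\|^2$, by the invariance of \eqref{eq:norm}. To estimate that factor, write $h=uak'$ in Iwasawa coordinates on $H$, with $a=\diag(a_1,\dots,a_r,1)$. Then $\det a=\prod_{j\le r}(a_j/a_{j+1})^j$, where $a_n=1$.

For $p\nmid q$, the Casselman--Shalika formula and Cauchy's identity give
\[
I_p=\sum_{\nu_1\ge\dots\ge\nu_r\ge0}|S_{(\nu,0)}(\alpha_{p,1},\dots,\alpha_{p,n})|^2\,p^{-(1+\eps)\sum_j\nu_j}\le L(\pi_p\times\tilde\pi_p,1+\eps).
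\]
By \eqref{eq:li}, the product of these factors is $\ll T^\eps$.

For $p\mid q$, the principal congruence subgroup of level $q$ is normal in $K_p$. So $W_p(hk)\ne0$ forces $|a_j/a_{j+1}|_p\le|q|_p^{-1}$ for each $j$. Thus $I_p\le|q|_p^{-n^2\eps}\|W_p\|^2$. By \eqref{eq:Wp}, the product of these factors is $\ll q^{O(\eps)}\le T^{O(\eps)}$.

For $v=\infty$, consider the element $U=E_{12}E_{23}^2\cdots E_{r,n}^r$ of the enveloping algebra. Every Whittaker function $W'$ satisfies $|(\pi(U)W')(a)|\asymp|\det a|\,|W'(a)|$. Take $W'=\pi(k'k)W_\infty$, and expand $\Ad(k'k)^{-1}U$ in monomials. This gives
\[
|\det h|\,|W_\infty(hk)|\ll\sum_{U'}|(\pi(U')W_\infty)(hk)|,
\]
where $U'$ runs over the monomials of degree $n(n-1)/2$ in the matrix units. Since $W_\infty$ is controlled, the measure $|W_\infty(hk)|^2\,dh\,dk$ has total mass $O(1)$, and it assigns to $|\det h|^2$ an integral $O(T^{n^2})$. By H\"older's inequality, $I_\infty\ll T^{O(\eps)}$.

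This proves \eqref{eq:ht1}, and with it Theorem \ref{thm:growth}. \qed

\section{The multiplicity bound: proofs}

Here we prove Theorem \ref{thm:mult}.

\subsection{Cyclic vectors}
Consider the matrix with rows $e_n^\top\tau^k$, and the matrix with columns $\tau^ke_n$, where $0\le k\le r$. \emph{Both have inverses of size $O(1)$.} For the first, note that $e_n^\top\tau^k$ equals $e_{n-k}^\top$ plus a bounded combination of the $e_j^\top$ with $j>n-k$. The second is equal to $\tau^r$, since $\tau^ke_n=\tau^re_{k+1}$. This is the only point at which the lower bound in \eqref{eq:upg} is needed.

\begin{proof}[Proof of Theorem \ref{thm:mult}(i)]
The derivative of $b\mapsto\sigma(b)^{-1}E\sigma(b)$ at $0$ sends $(x,y)$ to $[E,X]$, where $X=\sum_j x_jE_{jn}+\sum_j y_j\tau^j$. If $[E,X]=0$, then the last row of $X$ is a multiple of $e_n^\top$. This forces $y=0$, and then $x=0$. So the derivative is an isomorphism onto the tangent space of $\mathcal P$.

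Since $\tau$ ranges over a compact set, the inverse function theorem gives the injectivity and the estimate $\kappa\asymp1$ on a fixed neighborhood of $0$. Moreover, $\mu$ is invariant under conjugation by the centralizer of $\tau$, so
\[
\mu\bigl(\sigma(b)^{-1}E\sigma(b)\bigr)=\mu\Bigl(E-\sum_j x_jE_{jn}\Bigr)=\mu(E)+O(cT^{-1/2})\qquad(b\in B_c).
\]
Thus, for any given $\eta$, assertion (i) holds once $c$ is small enough.
\end{proof}

\subsection{Transversality}
The next lemma determines our choice of $\eta$.

\begin{lemma}\label{lem:trans}
Let $\eta$ be a sufficiently small constant. Let $\Pi_0\in\mathcal S$ and $\Pi\in\mathcal P$, with $d:=|\Pi-\Pi_0|>0$. Put $z(t)=\exp(t(1-\Pi_0))$ and
\[
\mathcal T=\{t\in[0,1]:\ z(t)^{-1}\Pi z(t)\in\mathcal S\}.
\]
Then $\mathcal T$ is empty unless $d\le\frac12$, and its measure is $\ll_\eta T^{-1/2}/d$.
\end{lemma}

\begin{proof}
In this proof, implied constants do not depend on $\eta$. Write $D=\Pi-\Pi_0=D_0+D_++D_-$, where
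\[
D_+=\Pi_0D(1-\Pi_0),\qquad D_-=(1-\Pi_0)D\Pi_0.
\]
Then
\[
z(t)^{-1}\Pi z(t)-\Pi_0=z(t)^{-1}Dz(t)=D_0+e^tD_++e^{-t}D_-.
\]
Suppose that $\mathcal T$ is nonempty. For $t\in\mathcal T$, the left side has norm at most $2\eta$. Hence $d\ll\eta$, which gives the first claim.

The relation $\Pi^2=\Pi$ reads $D=\Pi_0D+D\Pi_0+D^2$. Its diagonal blocks show that $D_0\ll d^2$. Consequently $|D_+|+|D_-|\gg d$.

We have $D_+=v_0w$ for some row vector $w$, where $v_0=\Pi_0e_n=e_n+O(\eta)$. Then $\mu(D_+)=(w\tau^kv_0)_k$, and the matrix with columns $\tau^kv_0$ has bounded inverse. So $|\mu(D_+)|\gg|D_+|$. Using the rows $e_n^\top\Pi_0\tau^k$, we see in the same way that $|\mu(D_-)|\gg|D_-|$. There is therefore a coordinate $\mu_k$ of $\mu$ for which $a=\mu_k(D_+)$ and $b=\mu_k(D_-)$ satisfy $|a|+|b|\gg d$.

Set $g(t)=ae^t+be^{-t}$. On $[0,1]$, we have $|g|+|g'|\gg|a|+|b|\gg d$. On $\mathcal T$, we have
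\begin{equation}\label{eq:sublevel}
|g(t)+\mu_k(D_0)|\le2T^{-1/2}.
\end{equation}
We may assume that $T^{-1/2}\le\eta d$, since otherwise the required bound is trivial. Then \eqref{eq:sublevel} implies that $g(t)\ll\eta d$, and hence that $|g'(t)|\gg d$. The function $g'$ has at most one zero. So \eqref{eq:sublevel} cuts out at most two subintervals of $[0,1]$, each of length $\ll T^{-1/2}/d$.
\end{proof}

\subsection{Counting idempotents}
Let $\Lambda$ be a lattice and let $Y\ge2$. Let $\mathcal P(\Lambda,Y)$ be the set of idempotents $vw/(wv)$ with
\[
w\in\Lambda,\qquad v\in\Lambda^*,\qquad wv\ne0,\qquad|v|\,|w|\le Y.
\]

\begin{lemma}\label{lem:balls}
Suppose that $\Lambda$ has a nonzero vector of length at most $\rho$, and that $\Lambda^*$ has one of length at most $2Y/\rho$. Then
\[
\mathcal N(\Lambda,5\rho)\,\mathcal N(\Lambda^*,2Y/\rho)\ll Y^n\htt(\Lambda).
\]
\end{lemma}

\begin{proof}
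By \eqref{eq:mink}, the hypotheses give $m_1\le\rho\ll Ym_n$. So $\rho'=\min(\rho,m_n)$ lies in $[m_1,m_n]$ and satisfies $\rho/Y\ll\rho'\le\rho$. By \eqref{eq:mink} again,
\[
\mathcal N(\Lambda,5\rho)\ll\Bigl(\frac\rho{\rho'}\Bigr)^n\prod_i\max\Bigl(1,\frac{\rho'}{m_i}\Bigr),\qquad
\mathcal N\Bigl(\Lambda^*,\frac{2Y}\rho\Bigr)\ll\Bigl(\frac{Y\rho'}\rho\Bigr)^n\prod_i\max\Bigl(1,\frac{m_i}{\rho'}\Bigr).
\]
The product of the right sides is $Y^n\prod_i\max(\rho'/m_i,m_i/\rho')$. Its logarithm is convex in $\log\rho'$, so it is largest at $\rho'=m_1$ or at $\rho'=m_n$. Now use \eqref{eq:ht}.
\end{proof}

\begin{lemma}\label{lem:count}
For $\Pi_0\in\mathcal P(\Lambda,Y)$ and $0<d\le\frac12$, we have
\[
\#\{\Pi\in\mathcal P(\Lambda,Y):\ 0<|\Pi-\Pi_0|\le d\}\ll d\,Y^n(\log Y)\htt(\Lambda).
\]
\end{lemma}

\begin{proof}
Represent $\Pi_0$ and $\Pi$ by pairs $(v_0,w_0)$ and $(v,w)$ of primitive vectors. At least one of the following holds:
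\[
\text{(A)}\quad w\ne\pm w_0\ \text{ and }\ |v|\,|w_0|\le Y;\qquad\qquad\text{(B)}\quad v\ne\pm v_0\ \text{ and }\ |v_0|\,|w|\le Y.
\]
Indeed, if $v=\pm v_0$ then (A) holds, and if $w=\pm w_0$ then (B) holds. Otherwise, use that $|v||w_0|\cdot|v_0||w|\le Y^2$. Transposition exchanges $\Lambda$ with $\Lambda^*$ and (A) with (B), so we need only count the $\Pi$ of type (A).

Since $w\Pi=w$ and $\Pi v=v$, we have $|w-w\Pi_0|\le d|w|$ and $|v-\Pi_0v|\le d|v|$. The first inequality gives $\dist(w,\R w_0)\le d|w|$. The second shows that the integer $w_0v$ is nonzero, so that $|v||w_0|\ge1$. Thus $|w_0|\le Y/|v|\le Y|w_0|$. Choose $\rho=2^k|w_0|$, with $k$ an integer, so that $Y/|v|\le\rho<2Y/|v|$. Then $0\le k\ll\log Y$, we have $|v|\le2Y/\rho$, and $w$ lies in
\[
\Sigma=\{w\in\Lambda:\ |w|\le\rho,\ 0<\dist(w,\R w_0)\le d\rho\}.
\]

By Lemma \ref{lem:balls}, it remains to show that $\#\Sigma\le d\,\mathcal N(\Lambda,5\rho)$. Let $w_1\in\Sigma$ be at maximal distance from $\R w_0$. For each integer $0\le j\le1/d$, choose $l_j\in\Z$ with $|3jw_1-l_jw_0|\le4\rho$. This is possible because $|w_0|\le\rho$. The translates $\Sigma+3jw_1-l_jw_0$ lie in the ball of radius $5\rho$. They are disjoint, because their projections orthogonal to $w_0$ are disjoint. There are at least $1/d$ of them, and the claim follows.
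\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}(ii)]
Let $x\in\mathcal X$ and $\Lambda=\Lambda(x)$. For $\gamma\in H(\Q)Z(\Q)\backslash G(\Q)$, put $\Pi_\gamma=(\gamma x_\infty)^{-1}E(\gamma x_\infty)$. These idempotents are distinct. Let $\Pi_0\in\mathcal S$ be the one attached to the trivial coset, and define $z(t)$ as in Lemma \ref{lem:trans}. Then $z_tx_\infty=x_\infty z(t)$. For $0\le t\le 1$, the matrices $z(t)^{\pm1}$ are bounded, so
\begin{equation}\label{eq:htz}
\htt(z_tx)=\htt(\Lambda z(t))\asymp\htt(\Lambda).
\end{equation}

Suppose that $\gamma z_tx\in\mathcal X$ for some $t\in[0,1]$. The first condition in \eqref{eq:X} says that $z(t)^{-1}\Pi_\gamma z(t)\in\mathcal S$. By Lemma \ref{lem:trans}, we then have $|\Pi_\gamma-\Pi_0|\le\frac12$, and so $|\Pi_\gamma|\le2$.

The second condition in \eqref{eq:X} says that right multiplication by $m\Pi_\gamma$ maps $\Lambda$ into itself, for some $1\le m\le4L^2$. This endomorphism has rank one and trace $m$. It therefore equals $vw$ for some $w\in\Lambda$ and $v\in\Lambda^*$ with $wv=m$. Moreover, $|v||w|=m|\Pi_\gamma|\le8L^2$. Thus $\Pi_\gamma\in\mathcal P(\Lambda,8L^2)$. In particular, this holds for $\Pi_0$.

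The trivial coset contributes $1$ to $\int_0^1M(z_tx)\,dt$. By Lemma \ref{lem:trans}, any other coset contributes $\ll\min(1,T^{-1/2}/|\Pi_\gamma-\Pi_0|)$. Let $d$ run over the powers of $2$ in $[T^{-1/2},\frac12]$. By Lemma \ref{lem:count},
\begin{align*}
\int_0^1M(z_tx)\,dt&\ll1+\sum_d\frac{T^{-1/2}}d\,\#\{\Pi\in\mathcal P(\Lambda,8L^2):\ 0<|\Pi-\Pi_0|\le d\}\\
&\ll1+T^{-1/2}L^{2n}(\log T)^2\htt(\Lambda).
\end{align*}
We conclude by \eqref{eq:htz} and the lower bound $\htt(\Lambda)\gg1$.
\end{proof}

This completes the proofs of the three auxiliary theorems, and hence of Theorems \ref{thm:main} and \ref{thm:t}.

\end{document}
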